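\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\let\Im\undefined
\let\Re\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[GOE Statistics on Tree-like Expanders]{Random Matrix Statistics throughout the AC Spectrum of Random Schr\"odinger Operators on Tree-like Expander Graphs}
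\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Schr\"odinger operators with an independent random potential on an arbitrary, non-random sequence of regular expander graphs which converge locally to a tree. At every energy in the absolutely continuous regime of the tree operator, whatever the strength of the disorder, the local eigenvalue statistics are shown to be those of the Gaussian orthogonal ensemble. The eigenfunctions there extend over the whole graph and have Gaussian entries. The proof rests on a convexity property of the disorder average, and on the uniqueness of the non-real solution of the tree recursion at real energy.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the finite-volume meaning of the absolutely continuous (AC) spectrum of random Schr\"odinger operators on trees. We show that wherever the tree operator has AC spectrum, its counterpart on any large tree-like expander has the level statistics of the Gaussian orthogonal ensemble (GOE).

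The operators are given by
\begin{equation}\label{eq:H}
 (H\psi)_x=(A\psi)_x+V_x\psi_x ,\qquad (A\psi)_x=\sum_{y\sim x}\psi_y ,
\end{equation}
on a regular graph of degree $K+1\ge3$. The $V_x$ are independent and identically distributed (iid), with a bounded density $\varrho$ and $\E\log(1+|V_x|)<\infty$. The strength of the disorder is included in $\varrho$ and is arbitrary.

On the regular tree $\T$, AC spectrum at weak disorder was first established by Klein \cite{Kl}. Aizenman, Sims and Warzel \cite{ASW} traced its stability to the uniqueness, in the upper half plane $\C^+$, of the solution of the Green function recursion at real energy. Aizenman and Warzel \cite{AW05} derived this uniqueness for radial quasi-periodic backgrounds from the existence of Bloch--Floquet states. The AC regime has since been followed far beyond weak disorder \cite{AW13,AL,DS}.

The spectral statistics conjecture associates AC spectrum with random matrix statistics, and pure point spectrum with Poisson statistics. Finite subtrees do not test it, since their boundary produces Poisson statistics at all energies \cite{AW06}. The natural test is provided by finite regular graphs with few short loops. For these, Poisson statistics are known in certain regimes of localization \cite{Ge}. On the delocalized side it has been debated whether part of the AC regime has multifractal eigenfunctions \cite{DAKS,TMS}.

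GOE statistics for the adjacency matrix of a \emph{random} regular graph of fixed degree were recently proven in \cite{OA2,HHW}. The result closest to ours is \cite{OA1}, which extends this to a sufficiently weak, uniformly distributed potential, at energies inside the spectrum of $A$. Also for random regular graphs, of large degree, \cite{LL} obtains delocalization in macroscopic energy windows up to the mobility edge. For non-random expanders, quantum ergodicity is known at weak disorder \cite{AS}. That is again a statement about averages over macroscopic windows.

Here we prove the delocalized half of the conjecture for every sequence of tree-like expanders, at every energy of the AC regime. The graph is fixed and the potential is the only source of randomness, so edge switchings and the counting of graphs are unavailable. They are replaced by the following observation. If the potential at a sparse set of vertices is Cauchy distributed, then the averaged law of a wave is, up to a determinant, a \emph{log-concave} mixture of Gaussian measures. On an expander the only flat direction of this mixture is the overall scale of the wave. Vertices at which a general potential is effectively Cauchy distributed are supplied by rare, nearly radial configurations, which act as mirrors.

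Several ingredients have precedents. Entropy arguments for eigenvectors smoothed by a Gaussian field appear in \cite{BS,DM,OA2}. Gaussian eigenvector entries are combined with a finite-rank symmetry in \cite{OA2,HHW}. The convexity we use is akin to that of the hyperbolic sigma model \cite{SZ}. The recovery of the sine process from large Cauchy matrices goes back to \cite{BO}; see also \cite{AW15}.

\section{Random Schr\"odinger operators on regular tree graphs}

\subsection{Remarks on the AC spectrum}
Let $G(z)=(H-z)^{-1}$. For neighbors $x,y\in\T$, let $\Gamma_{y\to x}(z)$ be the diagonal Green function at $y$ of the branch which contains $y$ when $x$ is deleted. It obeys
\[
 \Gamma_{y\to x}=\Big(V_y-z-\sum_{v\sim y,\,v\ne x}\Gamma_{v\to y}\Big)^{-1}.
\]
At a real energy this becomes the distributional equation \cite{AAT}
\begin{equation}\label{eq:rde}
 \Gamma\overset{d}{=}\Big(V-E-\sum_{i=1}^K\Gamma_i\Big)^{-1},\qquad \Im\Gamma\ge0 ,
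\end{equation}
in which the $\Gamma_i$ are independent copies of $\Gamma$, independent of $V$. The \emph{AC regime} is the set
\[
 \Sigma:=\Big\{E\in\R:\ \limsup_{\eta\downarrow0}\,\E\min\{1,\Im\Gamma_{y\to x}(E+i\eta)\}>0\Big\}.
\]
The following is proven in Section~\ref{sec:tree}.

\begin{proposition}\label{prop:bv}
For each $E\in\Sigma$ the limits $\Gamma_{y\to x}(E+i0)$ and $G(0,0;E+i0)$ exist in probability and lie in $\C^+$. Moreover, $\bar g:=\E\Im G(0,0;E+i0)\in(0,\infty)$.
\end{proposition}

\begin{remarks}
\begin{enumerate}
\item The set $\Sigma$ is an essential support of the almost-sure AC spectrum, and $\bar g/\pi$ is the density of states.
\item Large parts of $\Sigma$ are identified in \cite{Kl,ASW,AW13,DS}. For Gaussian disorder and large $K$, in the range of disorder treated in \cite{AL}, it contains the whole interval between the two mobility edges (see \cite[Section~2]{LL}). None of these results is used below.
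\end{enumerate}
\end{remarks}

\subsection{Green functions with absorption}
Fix $E$. Let $U$ be a complex potential whose \emph{absorption} $\eta_x:=-\Im U_x$ is bounded below by a positive constant, and set $G=(A+U-E)^{-1}$. The choice $U=V-i\eta$ gives $G(E+i\eta)$. By the Combes--Thomas estimate, $G\delta_x$ is determined up to a small error in $\ell^2$ by a large ball around $x$. We have
\begin{equation}\label{eq:ward}
 \Im G(x,x)=\sum_y\eta_y|G(x,y)|^2,\qquad G(x,x)=\frac1{U_x-\sigma_x},
\end{equation}
where the self-energy $\sigma_x\in\C^+$ does not depend on $U_x$. On the tree, $\sigma_x=E+\sum_{y\sim x}\Gamma_{y\to x}$. In particular $\int\Im G(x,x)\,d\Re U_x=\pi$, which is the Wegner estimate. Since $\Im G(x,x)\le1/\Im\sigma_x$, it also follows that
\begin{equation}\label{eq:ui}
 \E\big[\Im G(x,x);\ \Im G(x,x)>t\big]\le\pi C\,\Pp(\Im\sigma_x<1/t)
\end{equation}
whenever $\Re U_x$ is independent of $\sigma_x$ and $\eta_x$ and has a density bounded by $C$.

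On a finite graph we define the \emph{amplitudes} of a real function $\phi$ by
\[
 \alpha_x(\phi):=\eta_x^{-1/2}\big((A+U-E)\phi\big)_x .
\]
Regarding $\eta$ as a diagonal matrix, $\Im G=G\eta\overline G$. Therefore
\begin{equation}\label{eq:S}
 \|\alpha\|^2=\langle\phi,(\Im G)^{-1}\phi\rangle,\qquad \overline\alpha=S\alpha,\qquad S:=1+2i\,\eta^{1/2}G\eta^{1/2},
\end{equation}
and $S$ is symmetric and unitary. If $\phi$ has the centered Gaussian law $N(0,\Im G)$, then
\begin{equation}\label{eq:cov}
 \E\,\overline{\alpha_x}\alpha_y=\delta_{xy},\qquad \E\,\overline{\alpha_x}\,\overline{\alpha_y}=S_{xy}.
\end{equation}

\section{Tree-like expanders and the main result}

\begin{definition}
A sequence of $(K+1)$-regular graphs $\G_N$, with $N\to\infty$ vertices, is a sequence of \emph{tree-like expanders} if:
\begin{enumerate}
\item for each $R$, the ball of radius $R$ is a tree for all but $o(N)$ centers;
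\item for each $\epsilon>0$ there is $\epsilon'>0$ such that, for large $N$, every set of between $\epsilon N$ and $(1-\epsilon)N$ vertices has at least $\epsilon'N$ boundary edges.
\end{enumerate}
\end{definition}

\begin{remarks}
\begin{enumerate}
\item A uniform spectral gap implies the second condition. Examples include the Ramanujan graphs of \cite{LPS} and almost every sequence of random regular graphs. No rate is required in the first condition.
\item Some expansion is necessary. The disjoint union of two graphs yields a superposition of two independent spectra.
\end{enumerate}
\end{remarks}

Let $E_j$ and $\psi_j$ be the eigenvalues and the real orthonormal eigenfunctions of \eqref{eq:H} on $\G_N$. By $\mathrm{Sine}_1$ we denote the bulk limit of the GOE with intensity $1/\pi$. It is also the limit, as $k\to\infty$, of $k/2$ times the eigenangles of the circular orthogonal ensemble $\mathrm{COE}(k)$ \cite{Me}.

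\begin{theorem}\label{thm:main}
Let $\G_N$ be tree-like expanders and let $E\in\Sigma$. Then the point process $\sum_j\delta_{N\bar g\,(E_j-E)}$ converges in distribution, in the vague topology, to $\mathrm{Sine}_1$.
\end{theorem}

Hence the assumptions are as above from now on. We say that a limit relation holds \emph{for most $x$} if it holds in probability when $x$ is chosen uniformly at random. Choose $\eta^\circ_N\to0$ so slowly that $N\eta_N^\circ\to\infty$ and that, for most $x$ and uniformly in $\eta\ge\eta_N^\circ$, the Green function $G(x,x;E+i\eta)$ on $\G_N$ is approximated by that of a tree ball around $x$. Set
\[
 g_x:=G(x,x;E+i\eta^\circ_N).
\]
By Proposition~\ref{prop:bv}, $g_x$ is approximated in probability by functions of the potential in balls of fixed radius. Thus the empirical distribution of $(V_x,g_x)$ converges to the law $\Lambda$ of $(V_0,G(0,0;E+i0))$ on $\T$.

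\begin{theorem}\label{thm:ef}
Under the same assumptions:
\begin{enumerate}
\item If $\eta_N\to0$ and $N\eta_N\to\infty$, then $G(x,x;E+i\eta_N)-g_x\to0$ for most $x$.
\item Fix $L<\infty$. Uniformly over the unit vectors $\psi$ in the span of the $\psi_j$ with $|E_j-E|\le L/N$, the empirical distribution of
\[
 \big(V_x,\ g_x,\ \sqrt{N\bar g/\Im g_x}\ \psi(x)\big),\qquad x\in\G_N,
\]
converges in probability to $\Lambda\otimes N(0,1)$, and $N\psi(x)^2$ is uniformly integrable.
\end{enumerate}
\end{theorem}

In particular, no part of the AC regime has eigenfunctions concentrated on a vanishing fraction of the vertices. We obtain no rates of convergence, and we do not treat singular distributions or the statistics outside $\Sigma$.

\begin{definition}
A sequence of random real functions $\psi$ on $\G_N$, jointly distributed with $V$, is \emph{admissible} if $\E\|(H-E)\psi\|^2=o(N)$ and
\begin{equation}\label{eq:adm}
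 \int_\R\E[\psi_x^2\,|\,V]\,dV_x\le C
\end{equation}
for all $N$, all $x$, and all values of the potential at the other vertices.
\end{definition}

Both theorems are derived in Section~\ref{sec:proof} from the following statement.

\begin{proposition}\label{prop:wave}
For any admissible $\psi$ there is a tight sequence of random variables $c\ge0$ such that the L\'evy--Prokhorov distance between $\Lambda\otimes N(0,c)$ and the empirical distribution of $(V_x,g_x,\psi_x/\sqrt{\Im g_x})$ tends to zero in probability.
\end{proposition}

\section{Uniqueness of the non-real solution of the tree recursion}\label{sec:tree}

\subsection{Uniqueness}
For any solution of \eqref{eq:rde} the probability $q$ that $\Im\Gamma=0$ satisfies $q=q^K$. A solution is therefore either real or carried by $\C^+$. The next lemma is a non-perturbative relative of the hyperbolic contraction in \cite{FHS}.

\begin{lemma}\label{lem:unique}
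Let $(a,a')$ be a random pair in $\C^+\times\C^+$ whose law is preserved when \eqref{eq:rde} is applied to both components with the same $V$. Then $a=a'$ almost surely. Consequently, \eqref{eq:rde} has at most one non-real solution.
\end{lemma}

\begin{proof}
Let $(a_i,a_i')$, $0\le i\le K$, be independent copies of the pair, and set
\[
 b=\Big(V-E-\sum_{i\ge1}a_i\Big)^{-1},\qquad g=\frac b{1-a_0b}=\Big(V-E-\sum_{i\ge0}a_i\Big)^{-1},
\]
and likewise $b',g'$. Then $(b,b')$ is an independent copy of $(a_0,a_0')$, and
\begin{equation}\label{eq:bb}
 \Im b=|b|^2\sum_{i\ge1}\Im a_i,\qquad b-b'=bb'\sum_{i\ge1}(a_i-a_i').
\end{equation}

We first check that $\E|a|<\infty$. By \eqref{eq:bb}, the function $f(r)=\Pp(\Im a<e^{-r})$ satisfies
\[
 f(r)\le\Pp(|b|<e^{-r/4})+f(r/2)^K .
\]
The first term is integrable on $[0,\infty)$, since $\E\log(1+|V|)<\infty$ and $\Pp(|a|>t)\le C/t$. The second is at most $f(r/2)/4$ for large $r$. Hence $f$ is integrable. Integration over $V$ gives $\E|b|\le C+C\,\E\log_+(1/\Im a_1)<\infty$.

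Put $d_i=a_i-a_i'$ and $y_i=(\Im a_i\Im a_i')^{1/2}$. By \eqref{eq:bb} and the Cauchy--Schwarz inequality,
\begin{align*}
 \frac{|a_0-a_0'|\,(\Im b\Im b')^{1/2}}{|1-a_0b|\,|1-a_0'b'|}&\ge|gg'|\,|d_0|\sum_{i\ge1}y_i,\\
 \frac{|b-b'|\,(\Im a_0\Im a_0')^{1/2}}{|1-a_0b|\,|1-a_0'b'|}&=|gg'|\,y_0\Big|\sum_{i\ge1}d_i\Big| .
\end{align*}
The left sides have the same law. By exchangeability, the first right side has the same mean as $|gg'|\,y_0\sum_{i\ge1}|d_i|$. This mean is finite, because $\int|gg'|y_0\,dV\le\pi$. It follows that $|\sum_{i\ge1}d_i|=\sum_{i\ge1}|d_i|$ almost surely.

Since $K\ge2$ and the $d_i$ are independent, $a-a'$ lies on a deterministic ray from the origin. If it were non-zero with positive probability, \eqref{eq:bb} would give $bb'>0$ with positive probability. That is impossible for $b,b'\in\C^+$.

Finally, any two solutions have a coupling which is preserved by the recursion, by the Schauder--Tychonoff theorem on the compact convex set of their couplings.
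\end{proof}

\subsection{Stability under sparse absorption}
Give each vertex a label, so that the pairs (potential, label) are iid, and let the label \emph{mark} the vertex with probability $p$. A \emph{sparse modification} replaces $V_x-i\eta$, at some of the marked vertices, by a value from a compact subset of the lower half plane. The rule for this is to be invariant under automorphisms, and to depend on the potentials and labels within a bounded range.

If such a rule selects a set $\mathcal B$ of modified vertices, let
\[
 m_{y\to x}:=\frac1{\Im\Gamma_{y\to x}}\sum_{v\in\mathcal B}\eta_v\,|G^{(x)}(y,v)|^2\in[0,1],
\]
where $G^{(x)}$ is the Green function of the branch. This is the fraction of the flux into the branch which is absorbed in $\mathcal B$.

\begin{proposition}\label{prop:stab}
Let $E\in\Sigma$. For any sequence of sparse modifications of fixed range with $p,\eta\to0$:
\begin{enumerate}
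\item $\Gamma_{y\to x}$ converges in probability to a limit $\Gamma_{y\to x}(E+i0)\in\C^+$, which depends only on $V$;
\item every subsequence has a further subsequence along which $m_{y\to x}$ converges in probability to a constant.
\end{enumerate}
Both statements hold, with the same limits, conditionally on the label of $x$.
\end{proposition}

\begin{proof}
With probability $1-O(p)$ there is no mark in the branch within range of $x$ or $y$. In that case $\Gamma_{y\to x}$ does not depend on the label of $x$, and the $K$ sub-branches enter through functions of their own data alone. Since $V$ has a bounded density, the laws of $\Gamma_{y\to x}$ are tight and all their limit points solve \eqref{eq:rde}.

As $E\in\Sigma$, there is a non-real solution, and it is unique by Lemma~\ref{lem:unique}. So $\E\min\{1,\Im\Gamma_{y\to x}\}$ has only two possible limit points, $0$ and some $\theta_*>0$. Without modifications this quantity is continuous in $\eta$, and hence tends to $\theta_*$. Now carry out each modification only with probability $q$. At fixed $\eta$ the quantity is continuous in $q\in[0,1]$, and the dichotomy holds uniformly in $q$. Thus the limit is $\theta_*$ also for $q=1$. By Lemma~\ref{lem:unique}, the joint law of any two such sequences, built on the same $V$, concentrates on the diagonal. This proves (i).

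Any limit law of $(\Gamma,m)$ is preserved by \eqref{eq:rde} together with the rule
\[
 m_b=\sum_{i\ge1}m_i\Im a_i\Big/\sum_{i\ge1}\Im a_i ,
\]
in the notation of Lemma~\ref{lem:unique}. The weight
\[
 W=\frac{\Im a_0\Im b}{|1-a_0b|^2}=|g|^2\Im a_0\sum_{i\ge1}\Im a_i
\]
is bounded, and symmetric in $a_0$ and $b$. Using this symmetry and then exchangeability,
\[
 \E[Wm_b^2]=\E[Wm_0^2]=\E\Big[|g|^2\Im a_0\sum_{i\ge1}m_i^2\Im a_i\Big].
\]
This is equality in Jensen's inequality, so $m_1=m_2$ almost surely. Being independent, they are constant.
\end{proof}

Proposition~\ref{prop:bv} follows from the case $p=0$ and the Wegner estimate.

The next lemma uses radial configurations of the potential. It reflects the instability of AC spectrum under radial disorder noted in \cite{AW05}.

\begin{lemma}\label{lem:supp}
For $E\in\Sigma$, the support of the law of $\sigma_x(E+i0)$ contains $\C^+$.
\end{lemma}

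\begin{proof}
It suffices to prove this for $\Gamma=\Gamma_{y\to x}(E+i0)$. Suppose that $|V-E|>2\sqrt K$ almost surely. Then the recursion gives $|\Gamma|<K^{-1/2}$, and the mean of the first identity in \eqref{eq:bb} yields a contradiction.

Hence the support of $\varrho$ contains uncountably many $v$ for which the M\"obius map $\gamma\mapsto(v-E-K\gamma)^{-1}$ is elliptic. Among these maps are two irrational rotations with different centers. The support of $\Gamma$ is invariant under both, and so under all rotations about the two centers. These generate a transitive group.
\end{proof}

\section{Convexity and the Gaussian law of approximate eigenfunctions}

In this section we prove Proposition~\ref{prop:wave}.

\subsection{Ports}
Fix $\ell>1$ and a small $\eps>0$. Choose $c_0>0$ so that $J=\{\varrho>c_0\}$ has positive measure. Taking $\sigma_*\in\C^+$ close above a density point of $J$, we arrange that the Cauchy distribution
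\[
 \frac{\eta_*\,dv}{\pi|v-\sigma_*|^2},\qquad\eta_*:=\Im\sigma_*,
\]
gives $J$ a mass of at least $e^{-\eps}$. Let $\varrho_0$ be its density conditioned on $J$. Define
\[
 \mathsf w(v):=\frac{v-\overline{\sigma_*}}{v-\sigma_*},\qquad s_x:=\frac{\sigma_x-\sigma_*}{\sigma_x-\overline{\sigma_*}} .
\]
The map $\mathsf w$ takes the lower half plane onto the unit disk, and the Cauchy distribution to the uniform one on the circle.

By Lemma~\ref{lem:supp} and martingale convergence, there are $R\ge1$ and an invariant event $\mathcal A_x$ of positive probability, determined by the potential in the punctured ball of radius $R$, such that on the tree at $E+i0$
\[
 \E\big[\,|s_x|\ \big|\ \mathcal A_x\big]\le\eps .
\]
Given $V$, mark the vertices with probabilities $p\varrho_0(V_x)/\varrho(V_x)$, independently of each other and of $\psi$. A \emph{port} is a marked vertex $u$ such that its $R$-ball is a tree, $\mathcal A_u$ holds, and no other mark is within distance $2R$. Let $X$ be the set of ports. Let $\F$ be generated by the marks and the potential off $X$. Given $\F$, the $V_u$ with $u\in X$ are iid with density $\varrho_0$.

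Let $\delta$ be the density of ports on $\T$, and set
\[
 n:=\delta N,\qquad \eta:=\delta/\ell .
\]
For $w=(w_u)_{u\in X}$ in the open polydisk, let $U^w$ equal $V-i\eta$ off $X$ and $\mathsf w^{-1}(w_u)$ at $u\in X$. Denote its Green function by $G^w$. Amplitudes $\alpha_u$ at ports always refer to $w=0$, i.e., to $U_u=\overline{\sigma_*}$. When $w_u=0$ one has $S_{uu}=s_u$.

The limits are taken in the order
\begin{equation}\label{eq:order}
 N\to\infty,\quad\text{then }p\to0,\quad\text{then }\eps\to0,\quad\text{then }\ell\to\infty .
\end{equation}
By a diagonal choice we may regard $p,\eps,\ell$ as slowly varying functions of $N$, and $o(\cdot)$ refers to this sequence. Since $N\to\infty$ first, Green functions may be computed on the tree, where Proposition~\ref{prop:stab} applies. Also $|X|=n(1+o(1))$ in probability.

We shall need an auxiliary set $Z$. For a fixed $M\in[1,\infty]$, it contains each vertex at distance greater than $R$ from all marks, independently with probability $\delta/M$.

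\begin{lemma}\label{lem:rates}
Let $U=U^0$ off $Z$ and $U=-i$ on $Z$.
\begin{enumerate}
\item If $M=\infty$, so that $Z=\emptyset$, then $\Im G(x,x)1_{x\notin X}$ is uniformly integrable. For most $x$, and for most ports $u$,
\[
 \delta\sum_{y\notin X}|G(x,y)|^2-4\bar g\Im G(x,x)\to0,\qquad \delta\eta_*\sum_{y\notin X}|G(u,y)|^2\to\bar g .
\]
\item If $M<\infty$, then
\[
 \E\sum_{x,y\in Z,\ x\ne y}|S_{xy}|^2\le\frac{n+o(n)}{M^2},\qquad \E\sum_{x\in Z,\ y\notin X\cup Z}|S_{xy}|^2=o(n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given the marks, the set $X$ depends on $V_x$ only through the status of at most one vertex. By the Wegner estimate, applied to both alternatives, the vertices $x\notin X$ within distance $R$ of a mark contribute $O(p)$ to the mean of $\Im G(x,x)$. For the other vertices outside $Z$, uniform integrability follows from \eqref{eq:ui} and Proposition~\ref{prop:stab}.

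Let $m_X$, $m_Z$ and $m_0=1-m_X-m_Z$ be the limiting fractions, as $p\to0$, of the flux absorbed in $X$, in $Z$ and elsewhere. A port emits the flux $\sum_{y\ne u}|S_{uy}|^2=1-|s_u|^2$, whose mean is $1-O(\eps)$. Sum $|S_{uy}|^2$ over $u\in X$ and over $y\in Z$, or $y\notin X\cup Z$, in both orders. This gives
\[
 (1-O(\eps))\,\delta\,m_Z\le\delta/M,\qquad (1-O(\eps))\,\delta\,m_0=4\eta\bar g\,m_X .
\]
Thus $m_Z\le(1+O(\eps))/M$ and $m_0=O(1/\ell)$. For $Z=\emptyset$ we get $\ell m_0\to4\bar g$. The stated relations are these fractions multiplied by the flux emitted at the vertex in question.
\end{proof}

\subsection{The role of expansion}
The expansion of $\G_N$ is used only in the next lemma.

\begin{lemma}\label{lem:conn}
Let $w=0$. Let $f:X\to\C$ be random, with $|f|\le1$ and
\[
 \E\sum_{u,v\in X}|S_{uv}|^2|f_u-f_v|^2=o(n).
\]
Then there is a random constant $f_*$ such that $f_u-f_*\to0$ for most ports $u$.
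\end{lemma}

\begin{proof}
Lift $U$ and $f$ to the universal cover $\T$ and use its Green function, with the first argument still summed over $\G_N$. This changes the sum above by $o(n)$.

For $y\sim x$, let $h_{xy}$ give the weight $\eta_*|G(x,u)|^2$ to each port $u$ in the branch through $y$. By Lemma~\ref{lem:rates}, for most $x$ its mass is $|G(x,x)|^2\Im\Gamma_{y\to x}+o(1)$. So these masses and their reciprocals are tight.

By \eqref{eq:ward}, the weight at distance greater than $j$ from $x$ is at most
\[
 \sum|G(x,v)|^2\Im\Gamma_{v'\to v}\le\sum|G(x,v)G(x,v')| ,
\]
summed over the edges $vv'$ from the sphere of radius $j$ to the next one. The weight decreases in $j$. At $j=L/\delta$ it is therefore at most $C\delta L^{-1}\sum_v|G(x,v)|^2$. By Lemma~\ref{lem:rates} this tends to zero for most $x$, if $L\to\infty$.

If $x$ lies on the path between $u$ and $v$, then $G(u,v)=G(u,x)G(x,v)/G(x,x)$. Restricting $u,v$ to distance at most $L/\delta$ from $x$, we get
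\[
 \sum_x\sum_{y\ne y'}\sum_{u,v}\frac{h_{xy}(u)h_{xy'}(v)}{|G(x,x)|^2}|f_u-f_v|^2\le\frac L\delta\sum_{u,v}|S_{uv}|^2|f_u-f_v|^2 .
\]
The right side is $o(N)$ if $L\to\infty$ slowly. Thus for most $x$ the function $f$ concentrates, under all the $h_{xy}$, at a single value $\bar f_x$.

For neighbors $x,x'\notin X$, the measure $h_{xx'}$ is proportional to $\sum_{y\ne x}h_{x'y}$. Hence $\bar f_x-\bar f_{x'}\to0$ for most edges. Expansion, applied to the level sets of $\Re\bar f$ and $\Im\bar f$, gives $\bar f_x-f_*\to0$ for most $x$. By uniform integrability,
\[
 \E\sum_{x\notin X}\sum_u\eta_*|G(x,u)|^2|f_u-f_*|^2=o(N).
\]
Summing over $x$ first and using Lemma~\ref{lem:rates}(i) proves the claim.
\end{proof}

\subsection{A log-concave representation of the disorder average}
In this subsection we condition on $\F$. Relative entropies $\D(\cdot|\cdot)$ are conditional ones, and estimates on them are understood in the mean.

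By \eqref{eq:S}, the precision form of $\gamma_w:=N(0,\Im G^w)$ is
\[
 Q_0(\phi)+\sum_{u\in X}q_{w_u}(\alpha_u),\qquad Q_0(\phi):=\sum_{x\notin X}|\alpha_x|^2,\qquad q_w(\alpha):=\frac{|\alpha-w\overline\alpha|^2}{1-|w|^2}.
\]
For $w=\tanh(r/2)e^{i\theta}$,
\begin{equation}\label{eq:q}
 q_w(\alpha)=e^{-r}(\Re e^{-i\theta/2}\alpha)^2+e^{r}(\Im e^{-i\theta/2}\alpha)^2 .
\end{equation}
The determinant of the precision form is a constant times $|P(w)|^2\prod_u\cosh^2(r_u/2)$, where
\[
 P(w):=\mathrm{const}\,\det(A+U^w-E)\prod_u(1-w_u),\qquad P(0)=1 .
\]
As a function of a single $w_u$, the polynomial $P$ is proportional to $1-w_us_u$. Here $s_u$ depends on the other $w_v$, and $|s_u|<1$.

From now on $\alpha=(\alpha_u)_{u\in X}$, regarded as a point of $\R^{2|X|}$. Let $Q(\alpha)\ge0$ be the minimum of $Q_0$ over all $\phi$ with these port amplitudes. Let $\mu$ be the law of $(w,\alpha(\phi))$ when $\phi$ has the law $\gamma_w$ and the $w_u$ are iid with the law
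\[
 \lambda(dw)\propto\frac{\sinh r\,dr\,d\theta}{\cosh(r/2)\sqrt{\cosh\ell-\cosh r}},\qquad 0<r<\ell .
\]
Note that $\int e^{-r}d\lambda\to0$ as $\ell\to\infty$. Define a probability measure $\nu$ by
\[
 d\nu\propto|P(w)|^{-1}d\mu\propto e^{-Q(\alpha)/2}\,d\alpha\prod_ue^{-q_{w_u}(\alpha_u)/2}\cosh(r_u/2)\,\lambda(dw_u).
\]

For fixed $r$ and uniform $\theta$, the variable $\tau=\log(q_w(\alpha)/|\alpha|^2)$ has a density proportional to $e^{\tau/2}(\cosh r-\cosh\tau)^{-1/2}$ on $(-r,r)$, with a constant independent of $r$. Since $\int_a^b[(b-c)(c-a)]^{-1/2}dc=\pi$, we obtain
\begin{equation}\label{eq:abel}
 \int e^{-q_w(\alpha)/2}\cosh(r/2)\,\lambda(dw)=\mathrm{const}\int_{-\ell}^\ell\exp\Big(\frac\tau2-\frac{e^\tau|\alpha|^2}2\Big)d\tau .
\end{equation}
We extend every law of $(w,\alpha)$ by variables $\tau_u$ which, given $(w,\alpha)$, are independent with densities proportional to the integrand on the right. This does not change relative entropies.

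Write $t=e^\tau$ for the diagonal matrix with two entries $e^{\tau_u}$ for each port. By \eqref{eq:abel}, under $\nu$ the conditional law of $\alpha$ given $\tau$ is $N(0,(Q+t)^{-1})$. The law of $\tau$ is proportional to $e^{-\Phi}$ on $[-\ell,\ell]^X$, with
\[
 \Phi(\tau)=\tfrac12\log\det(Q+e^\tau)-\tfrac12\sum_u\tau_u .
\]
\emph{This function is convex.} Indeed, set $B_\tau:=t^{1/2}(Q+t)^{-1}t^{1/2}$, so that $0\le B_\tau\le1$. The second derivative in a direction $Y$, again regarded as a diagonal matrix, is
\begin{equation}\label{eq:hess}
 \partial_Y^2\Phi(\tau)=\tfrac12\tr B_\tau Y(1-B_\tau)Y=\tfrac12\big\|B_\tau^{1/2}Y(1-B_\tau)^{1/2}\big\|_{\rm HS}^2 .
\end{equation}

We use the following standard inequalities \cite{BLM,Vi}, in which $\mathcal I(\mu|\nu)=\int|\nabla\log\frac{d\mu}{d\nu}|^2d\mu$.
\begin{itemize}
\item[(a)] If $\nu$ is a product measure, $\D(\mu|\nu)$ is at most the sum over the coordinates of the mean relative entropies of the one-coordinate conditional laws.
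\item[(b)] If $\nu=N(0,C)$, then $\D\le\frac12\|C\|\,\mathcal I$. Also, $\mu$ and $\nu$ can be coupled so that $\E\langle\alpha-\hat\alpha,C^{-1}(\alpha-\hat\alpha)\rangle\le2\D$. These are the inequalities of Gross and Talagrand.
\item[(c)] Let $\nu\propto e^{-\Phi}$ with $\Phi$ convex on a cube. Then $\D\le\mathrm{diam}\cdot\mathcal I^{1/2}$ (the HWI inequality). By McCann's displacement convexity of entropy, any $\mu,\mu'$ can be coupled so that
\[
 \E\big[\Phi(\tau)+\Phi(\tau')-2\Phi(\tfrac{\tau+\tau'}2)\big]\le\D(\mu|\nu)+\D(\mu'|\nu).
\]
\end{itemize}

The first consequence of convexity is that the determinant is immaterial.

\begin{lemma}\label{lem:ann}
$\D(\mu|\nu)=o(n)$.
\end{lemma}

\begin{proof}
In view of \eqref{eq:order} we may keep $\ell$ fixed. The fixed moments of $\alpha_u$ under $\mu(\cdot|w)$ and $\nu(\cdot|\tau)$ are then bounded by constants $C_\ell$. Proposition~\ref{prop:stab} gives $\E_\mu\sum_u|s_u|=o(n)$. By the chain rule, $\D(\mu|\nu)=D_1+D_2+D_3$, where the three terms belong to the laws of $\tau$, of $\alpha$ given $\tau$, and of $w$ given $\alpha$.

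Under $\nu$, the $w_u$ are independent given $\alpha$. Given $\alpha$ and the other $w_v$, the $\mu$-law of $w_u$ has a density with respect to its $\nu$-law which is proportional to $|1-w_us_u|$. That density is $1+O_\ell(|s_u|)$. By (a), $D_3=o(n)$.

Given $\tau$, the relative density of $\alpha$ is proportional to $\bar P(\alpha)=\E_\nu[\,|P|\,|\,\alpha]$. By the same comparison of conditional laws,
\[
 |\nabla_{\alpha_u}\log\bar P|=\tfrac12\big|\E_\mu[\nabla q_{w_u}|\alpha]-\E_\nu[\nabla q_{w_u}|\alpha]\big|\le C_\ell|\alpha_u|\,\E_\mu[\,|s_u|\,|\,\alpha].
\]
Since $(Q+t)^{-1}\le e^\ell$, (b) gives $D_2=o(n)$.

The $\tau_u$-derivative of the logarithm of the relative density of $\tau$ is
\[
 -\tfrac12e^{\tau_u}\big(\E_\mu[\,|\alpha_u|^2|\tau]-\E_\nu[\,|\alpha_u|^2|\tau]\big).
\]
By the coupling in (b), the sum over $u$ of its mean absolute values is at most $C_\ell\sqrt{nD_2}=o(n)$. Its fourth moments are bounded, so the sum of its mean squares is also $o(n)$. The cube has diameter $2\ell\sqrt{|X|}$, and (c) gives $D_1=o(n)$.
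\end{proof}

Now let $\psi$ be admissible. Set $w_u=\tanh(r_u/2)\,\mathsf w(V_u)$, with independent radii $r_u$ distributed as under $\lambda$. Given all these variables, let $\phi$ have the law $\gamma_w$. Denote by $\mu'$ the law of $(w,\alpha(\phi+\psi))$. Let $\tilde\phi$ be a field which generates $\mu$, as in its definition.

\begin{lemma}\label{lem:couple}
Given $\F$, the two constructions can be coupled so that, for a tight random scalar $b$,
\[
 \alpha_u(\phi+\psi-b\,\tilde\phi)\to0\quad\text{for most ports }u.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: $\D(\mu'|\nu)=o(n)$.} We have
\[
 \sqrt{\eta_*}\,\alpha_u(\psi)=((H-E)\psi)_u+(\overline{\sigma_*}-V_u)\psi_u .
\]
Since $\varrho_0(v)|v-\sigma_*|^2/\eta_*\le e^\eps/\pi$, condition \eqref{eq:adm} gives
\begin{equation}\label{eq:amp}
 \E\sum_{u\in X}|\alpha_u(\psi)|^2\le Cn ,
\end{equation}
with $C$ independent of all parameters. For $e^{i\theta}=\mathsf w(V_u)$ one has
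\[
 |\Im e^{-i\theta/2}\alpha_u(\psi)|\le\eta_*^{-1/2}|((H-E)\psi)_u| .
\]
Also $Q_0(\psi)\le\eta\|\psi\|^2+\eta^{-1}\|(H-E)\psi\|^2$. Shifting a Gaussian by $\psi$ costs half of its precision form at $\psi$, and the law of $w$ costs at most $\eps$ per port. By \eqref{eq:q} and the convexity of relative entropy,
\[
 \D(\mu'|\mu)\le Cn\Big(\eps+\ell^{-1}+\int e^{-r}d\lambda\Big)+o(n)=o(n).
\]

Turning on the $w_u$ one at a time, we write $\log|P|=\sum_u\log|1-w_u\tilde s_u|$, where $|\tilde s_u|<1$ and $\tilde s_u$ depends only on the earlier variables. Under $\mu$ these terms are martingale differences, with uniformly bounded exponential moments of order $\pm\frac12$. Hence $\E_\mu\log|P|=0$ and $\log\E_\mu|P|^\kappa\le C\kappa^2|X|$ for small $\kappa>0$. The entropy inequality yields
\[
 \E_{\mu'}\log|P|\le\kappa^{-1}\D(\mu'|\mu)+C\kappa|X| .
\]
Thus $\D(\mu'|\nu)=\D(\mu'|\mu)+\D(\mu|\nu)+\E_{\mu'}\log|P|=o(n)$.

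\emph{Step 2: tightness.} Call a sequence of random matrices of size $O(n)$ \emph{tight} if the mean fraction of singular values above $L$ tends to zero as $L\to\infty$, uniformly in large $N$. Call it \emph{negligible} if that fraction tends to zero with $N$ for every $L>0$. By Weyl's inequalities the tight sequences form an algebra, in which the negligible ones are an ideal.

If $w_u=0$, then by \eqref{eq:cov} the covariance of $\alpha_u$ has the eigenvalues $(1\pm|s_u|)/2$. For general $w_u$, the form $q_{w_u}-q_0$ is added to the precision. So if $|s_u|\le\frac12$, the largest eigenvalue of the covariance lies in $[\frac14,3]$. In both constructions $s_u\to0$ for most ports. With \eqref{eq:amp}, this shows that $\log|\alpha_u|$ is tight under both $\mu$ and $\mu'$. Given $\alpha$, the variable $e^{\tau_u}|\alpha_u|^2$ is $\chi_1^2$, conditioned on $|\tau_u|\le\ell$. Hence $\tau$ is tight under both laws.

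\emph{Step 3: the flat direction.} Couple the $\tau$-marginals of $\mu$ and $\mu'$ as in (c), and let $Y=\tau'-\tau$. By \eqref{eq:hess}, the matrix $B_{\hat\tau}Y(1-B_{\hat\tau})$ is negligible for some $\hat\tau$ on the middle half of the segment from $\tau$ to $\tau'$. Observe that
\[
 B_\tau Y(1-B_\tau)=t^{1/2}(Q+t)^{-1}\,YQ\,(Q+t)^{-1}t^{1/2}.
\]
For any two tight choices of $\tau$, the matrix $(Q+t_1)^{-1}(Q+t_2)=1+(Q+t_1)^{-1}(t_2-t_1)$ and its transpose are tight. So the displayed matrix is negligible for every tight choice, in particular for $0$ and for $\tau$.

It follows that $[B_0,Y]$ is negligible, and with it
\[
 [B_0,(Y-i)^{-1}]=-(Y-i)^{-1}[B_0,Y](Y-i)^{-1}.
\]
This commutator is bounded, so its squared Hilbert--Schmidt norm is $o(n)$. Now $B_0$ is the covariance of $\alpha$ for $w=0$. By \eqref{eq:cov}, its off-diagonal $2\times2$ blocks have squared norms $|S_{uv}|^2/2$. Lemma~\ref{lem:conn}, applied to $f=(Y-i)^{-1}$, shows that $Y-a$ is negligible for a tight scalar $a$.

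\emph{Step 4: coupling the amplitudes.} By the resolvent identity, $B_{\tau'}-B_{\tau+a}$ is negligible. By Step 3 so is $aB_\tau(1-B_\tau)$, and therefore also
\[
 B_{\tau+a}-B_\tau=(e^a-1)B_\tau(1-B_\tau)(1-B_\tau+e^aB_\tau)^{-1}.
\]
Consequently, in the mean,
\[
 \|B_\tau^{1/2}-B_{\tau'}^{1/2}\|_{\rm HS}^2\le\tr|B_\tau-B_{\tau'}|=o(n).
\]
By (b), Step 1 and Lemma~\ref{lem:ann}, the vectors $t^{1/2}\alpha$ and $t'^{1/2}\alpha'$ can be coupled to $N(0,B_\tau)$ and $N(0,B_{\tau'})$, respectively, with mean square error $o(n)$. Gluing the couplings gives $\E\|t^{1/2}\alpha-t'^{1/2}\alpha'\|^2=o(n)$. The claim follows with $b=e^{-a/2}$. The remaining variables are sampled from their conditional laws.
\end{proof}

\subsection{From the ports to all vertices}
We must still exclude an extended wave which is invisible at the ports. For this we use that random phases cannot be matched within a small subspace.

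\begin{lemma}\label{lem:net}
Let $V_1,\dots,V_m$ be independent with densities at most $2\varrho$, and set $\omega_x=(V_x+i)/(V_x-i)$. For each $\epsilon>0$ there is $\kappa>0$ with the following property. If $\mathcal U\subset\C^m$ is a real subspace of dimension at most $\kappa m$, then with probability at least $1-e^{-m}$ every $\beta\in\mathcal U$ satisfies
\[
 |\beta_x-\omega_x\overline{\beta_x}|\ge\kappa|\beta_x|
\]
for all but $\epsilon m$ indices $x$.
\end{lemma}

\begin{proof}
Divide $\C$ into equal sectors by $\lceil\pi/\kappa\rceil$ lines. The positions of the $\beta_x$ relative to these lines are the signs of $m\lceil\pi/\kappa\rceil$ linear forms on $\mathcal U$. By the face count for hyperplane arrangements there are at most $(C/\kappa^2)^{\kappa m}\le2^m$ sign patterns.

Given the pattern, a violation at $x$ requires $\omega_x$ to lie in a prescribed arc of length $O(\kappa)$. This has probability at most some $\pi_\kappa$, which tends to zero with $\kappa$. The probability of failure is at most $4^m\pi_\kappa^{\epsilon m}$.
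\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wave}]
Let $\chi=\phi+\psi-b\tilde\phi$ be as in Lemma~\ref{lem:couple}. We claim that $\chi_x\to0$ for most $x$.

Fix $\epsilon>0$ and the corresponding $\kappa$. Sample $Z$ independently of the coupling, with $M$ to be chosen. Take $S$ and the amplitudes for the potential in Lemma~\ref{lem:rates}. Then $S$ and $X$ do not depend on the potential on $Z$, which is iid with a density at most $2\varrho$.

There is a set $X_0\subset X$ of size $o(n)$ such that $\sum_{u\in X\setminus X_0}|\alpha_u(\chi)|^2=o(n)$. Consider the contribution of the vertices outside $X\cup Z$ to the $Z$-components of $S\alpha(\chi)$. For $\phi$ and $\tilde\phi$ its squared norm is $o(n)$, by \eqref{eq:cov} and Lemma~\ref{lem:rates}(ii). For $\psi$ the same holds because $Q_0(\psi)=o(n)$. So \eqref{eq:S} gives, in probability,
\begin{equation}\label{eq:obs}
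 \overline{\alpha_Z}-S_{ZZ}\alpha_Z=S_{ZX_0}\alpha_{X_0}+o(\sqrt n),\qquad\alpha=\alpha(\chi).
\end{equation}

The diagonal entries $S_{xx}=(\sigma_x-i)/(\sigma_x+i)$ converge in law to a variable in the open unit disk, which does not depend on $M$. The off-diagonal part of $S_{ZZ}$ is small for large $M$, by Lemma~\ref{lem:rates}(ii). We can therefore fix first $L$ and then $M$ so that, with probability at least $1-\epsilon$, the real-linear map on the left of \eqref{eq:obs} has at most $\kappa|Z|/2$ singular values below $1/L$. Then $\alpha_Z$ is within $o(\sqrt n)$ of a subspace of dimension at most $\kappa|Z|/2+2|X_0|$, which is determined by $S$ and $X_0$.

There are $e^{o(n)}$ possible sets $X_0$, so Lemma~\ref{lem:net} applies to all these subspaces at once. Moreover, for most $x\in Z$,
\[
 |\alpha_x-\omega_x\overline{\alpha_x}|\le2|((H-E)\chi)_x|\to0 ,
\]
since off $X$ the mean squares of $(H-E)\phi$ and $(H-E)\tilde\phi$ are at most $\eta$, by \eqref{eq:cov}. Hence $|\chi_x|\le|\alpha_x|\to0$ outside a fraction $\epsilon+o(1)$ of $Z$. As $Z$ is an independent sample of the vertices and $\epsilon$ is arbitrary, the claim follows.

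By Proposition~\ref{prop:stab}, the conditional variances of $\phi_x$ and $\tilde\phi_x$ are $\Im g_x+o(1)$ for most $x$. Their covariances vanish for most pairs, by \eqref{eq:ward}. Also, for most $x$ the pair $(V_x,g_x)$ is approximately $\F$-measurable. So the empirical distribution of $(V_x,g_x,\tilde\phi_x/\sqrt{\Im g_x})$ tends to $\Lambda\otimes N(0,1)$. Similarly, adding $\phi$ to $\psi$ multiplies the empirical characteristic function by $e^{-\xi^2/2}$. For bounded continuous $f$ and real $\xi$ we conclude that
\[
 e^{-\xi^2/2}\,\frac1N\sum_xf(V_x,g_x)\,e^{i\xi\psi_x/\sqrt{\Im g_x}}-e^{-b^2\xi^2/2}\int f\,d\Lambda\to0
\]
in probability. This is the assertion, with $c=(b^2-1)_+$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

From here on $G(z)=(H-z)^{-1}$ on $\G_N$. Recall that for a Herglotz function $h$, the quantity $\eta\Im h(E+i\eta)$ increases in $\eta$, while $\eta^{-1}\Im h(E+i\eta)$ decreases.

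\subsection{The Green function down to the level spacing}

\begin{proof}[Proof of Theorem~\ref{thm:ef}(i)]
Let $\eta_k=2^k\eta_N$, for $k$ from $0$ up to the first index at which $\eta_k\ge\eta_N^\circ$. Set
\[
 \vartheta_k=\frac1N\sum_x\min\{1,\Im G(x,x;E+i\eta_k)\}.
\]
At the top scale this converges to a constant $\vartheta>0$, and $\vartheta_{k-1}\ge\vartheta_k/2$. Choose a threshold uniformly in $[\vartheta/3,2\vartheta/3]$. Let $k^*$ be the largest $k$ for which $\vartheta_k$ is below the threshold, or $k^*=0$ if there is none. With high probability $\vartheta_{k^*}\ge\vartheta/6$.

A change of one $V_x$ changes $G(E+i\eta_k)$ by at most $2/\eta_k$ in trace norm, and so changes $\vartheta_k$ by at most $2/(N\eta_k)$. The oscillations in $V_x$ of the probabilities $\Pp(k^*=k|V)$ therefore sum to $O(1/N\eta_N)$.

Write $G^*=G(E+i\eta_{k^*})$ and let $\psi$ have the law $N(0,\Im G^*)$. By the preceding bound and the Wegner estimate, $\psi$ is admissible. By \eqref{eq:ward}, its covariances vanish for most pairs. Its empirical distribution is thus asymptotically the Gaussian mixture with the variances $\Im G^*(x,x)$. Proposition~\ref{prop:wave} forces
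\[
 \frac{\Im G^*(x,x)}{\Im g_x}-c\to0\quad\text{for most }x ,
\]
and $c$ is bounded away from zero because $\vartheta_{k^*}\ge\vartheta/6$.

Now replace $V_x$, at a random $x$, by an independent copy $V'$. The law of the potential is unchanged. With high probability $k^*$ is unchanged, and by the trace norm bound $c$ changes by $o(1)$. Write $G^*(x,x)=(V_x-\sigma)^{-1}$ and $g_x=(V_x-\sigma^\circ)^{-1}$. We obtain
\[
 \frac{\Im\sigma}{|V'-\sigma|^2}\cdot\frac{|V'-\sigma^\circ|^2}{\Im\sigma^\circ}-c\to0,
\]
where $V'$ is independent of $(\sigma,\sigma^\circ,c)$.

If $\sigma$ left the compact subsets of $\C^+$, the first factor would tend to zero, which is excluded. Two Poisson kernels which are proportional on a set of positive measure have the same pole. Hence $\sigma-\sigma^\circ\to0$, and $G^*(x,x)-g_x\to0$ for most $x$. In particular $\vartheta_{k^*}\to\vartheta$. So with high probability the threshold is never crossed, and $k^*=0$.
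\end{proof}

\subsection{Eigenfunctions}

\begin{proof}[Proof of Theorem~\ref{thm:ef}(ii)]
Every unit vector $\psi$ in the stated span satisfies
\begin{equation}\label{eq:dom}
 N\psi(x)^2\le2L\Im G(x,x;E+iL/N).
\end{equation}
For $M\ge L$ we have $\Im\sigma_x(E+iL/N)\ge(L/M)\Im\sigma_x(E+iM/N)$. By part (i), the reciprocal of the last factor is tight for any slowly divergent $M=M_N$. Since the divergence is arbitrarily slow, $1/\Im\sigma_x(E+iL/N)$ is tight. By \eqref{eq:ui}, the right side of \eqref{eq:dom} is uniformly integrable.

Select $\psi$ measurably so as to nearly maximize the distance from the asserted limit, with $\psi=0$ if the span is trivial. By \eqref{eq:dom}, $\sqrt N\psi$ is admissible, and Proposition~\ref{prop:wave} applies. Uniform integrability and $\|\psi\|=1$ give $c\,\bar g\to1$ on the event that the span is non-trivial.
\end{proof}

\subsection{Eigenvalues}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
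Let $\xi_j=N\bar g(E_j-E)$. By the Wegner estimate these points have a bounded intensity. We may pass to a subsequence along which they converge in law to a process $\xi$ of bounded intensity. Almost surely $\sum_j\xi_j^{-2}<\infty$ in the limit.

\emph{Step 1: the Green matrix at random vertices.} Fix $k$ and choose independent uniform vertices $x_1,\dots,x_k$. Write $g_a=g_{x_a}$ and define
\[
 F_N(\zeta)_{ab}=\frac{G(x_a,x_b;E+\zeta/N\bar g)-\delta_{ab}\Re g_a}{\sqrt{\Im g_a\Im g_b}},\qquad h_j(a)=\sqrt{\frac{N\bar g}{\Im g_a}}\,\psi_j(x_a).
\]
By Theorem~\ref{thm:ef}(i) and \eqref{eq:ward}, $F_N(iM)\to i\,1$ in probability as $N\to\infty$ and then $M\to\infty$. Moreover,
\[
 F_N(0)-\Re F_N(iM)=\sum_j\frac{M^2}{\xi_j(\xi_j^2+M^2)}\,h_jh_j^T ,
\]
and the terms with $|\xi_j|>M^2$ have total norm at most $M^{-1}\tr\Im F_N(iM)$.

By Theorem~\ref{thm:ef}(ii) and the Cram\'er--Wold device, the $h_j$ converge to independent standard Gaussian vectors in $\R^k$. In the limit, $\xi$, the family $(h_j)$, and the pair $(V_{x_1},g_1)$ are independent. It follows that $F_N(0)$ converges in law, jointly with these objects, to
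\begin{equation}\label{eq:F}
 F=\gamma\,1+\sum_j\frac{h_jh_j^T-1}{\xi_j}.
\end{equation}
The series converges in $L^2$ given $\xi$. The scalar $\gamma$ is the limit in probability of $\sum_{|\xi_j|\le M^2}M^2/(\xi_j(\xi_j^2+M^2))$, and does not depend on $k$. Thus $F$ is independent of $(V_{x_1},g_1)$, and its law is invariant under orthogonal conjugation.

\emph{Step 2: unitary invariance.} Let $\mathcal S=(F-i)(F+i)^{-1}$, a symmetric unitary matrix, and define $\mathcal S_N$ in the same way from $F_N(0)$. For $p\in\R^k$ put
\[
 q_a=\sum_bG(x_a,x_b;E)\,p_b,\qquad \beta_a=\frac{q_a-g_ap_a}{\sqrt{\Im g_a}} .
\]
Then $\mathcal S_N$ is characterized by $\mathcal S_N\overline\beta=\beta$ for all $p$.

Replace $V_{x_1}$ by an independent copy $V'=V_{x_1}+s$. The same $q$ then belongs to $p_1'=p_1+sq_1$, with the other $p_a$ unchanged. Also $g_1'=g_1/(1+sg_1)$, and $g_a'-g_a\to0$ for $a\ne1$. Substitution gives
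\[
 \beta_1'=e^{i\theta}\beta_1,\qquad\theta=-\arg(1+sg_1).
\]
In the limit, therefore, $\mathcal S$ has the same law as $W_\theta\mathcal SW_\theta^T$, where $W_\theta=\mathrm{diag}(e^{i\theta},1,\dots,1)$.

The angle $\theta$ is independent of $\mathcal S$. It has no atoms, since $\Im g_1>0$ and $V'$ has a density. So $|\E e^{im\theta}|<1$ for all integers $m\ne0$. By Fourier expansion in the angle, the law of $\mathcal S$ is invariant under every $W_\theta$. These matrices and $O(k)$ generate $U(k)$. Hence the law is invariant under $\mathcal S\mapsto W\mathcal SW^T$ for all unitary $W$, which characterizes $\mathrm{COE}(k)$.

\emph{Step 3: the limit $k\to\infty$.} By \eqref{eq:F}, for fixed $\xi$ and $L$,
\[
 \frac Fk=\sum_{|\xi_j|\le L}\frac1{\xi_j}\frac{h_jh_j^T}k+O(1/k)+\mathcal R,\qquad \E\big[\|\mathcal R\|_{\rm HS}^2\,\big|\,\xi\big]\le2\sum_{|\xi_j|>L}\xi_j^{-2}.
\]
The finitely many vectors $h_j/\sqrt k$ become orthonormal as $k\to\infty$. Thus the reciprocals of the eigenvalues of $F/k$ converge vaguely to $\xi$.

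By Step 2 these reciprocals are $-k\tan(\theta_a/2)$, where the $\theta_a$ are the eigenangles of $\mathrm{COE}(k)$. They converge in law to $\mathrm{Sine}_1$, which is symmetric under reflection. So every subsequential limit $\xi$ is $\mathrm{Sine}_1$.
\end{proof}

\end{document}
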